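\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SCon}{\mathcal S}
\newcommand{\Prim}{\mathcal P}
\newcommand{\Fl}{\mathcal F}
\newcommand{\rv}{\mathbf r}
\newcommand{\lv}{\mathbf l}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}
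\DeclareMathOperator{\im}{Im}

\title[Sharp error terms on translation surfaces]{The sharp error term in the prime geodesic theorem for typical translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a translation surface of genus at least two, with entropy $h$. We determine the size of the error term in the count of prime closed geodesics of length less than $T$, for Masur--Veech almost every $X$. The relative error is at most $\exp(-(\kappa+o(1))(\log T)^3)$, and it is this large for a sequence of $T$ tending to infinity. Here $\kappa=\pi c/(12h^2)$ and $c$ is a Siegel--Veech constant. For the lengths of circles and the volumes of balls the constants are $2\kappa$ and $3\kappa$. The proof uses Cantrell's trace-class operator to reduce the problem to Diophantine approximation. The main new ingredient is a non-divergence estimate for lattices which loses only a quasi-polynomial factor in the dimension.
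\end{abstract}

\maketitle

\section{Introduction}
A translation surface $X$ is a closed surface obtained by gluing Euclidean polygons by translations. It is flat away from a finite set $\mathcal X$ of singularities, and the cone angle at $x\in\mathcal X$ is $2\pi(k(x)+1)$ for an integer $k(x)\ge1$. We always assume that the genus is at least two, so that $\mathcal X\neq\emptyset$. A straight segment that joins singularities and meets none on the way is called a saddle connection, and its displacement in $\R^2$ is its holonomy vector. Let $\Hol(X)$ be the set of these vectors, taken without multiplicity. Eskin--Masur \cite{EM01} showed that for each connected component $\mathcal H$ of a stratum of unit area surfaces there is $c=c(\mathcal H)>0$ such that
\begin{equation}\label{eq:EM}
\#\{v\in\Hol(X):|v|\le R\}\sim \pi cR^2\quad\text{as }R\to\infty
\end{equation}
for Masur--Veech almost every $X\in\mathcal H$; see also \cite[Theorem 1.1]{NRW20}. Such Siegel--Veech constants were computed by Eskin--Masur--Zorich \cite{EMZ03}.

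A geodesic can turn when it meets a singularity, and so the number of closed geodesics grows exponentially. Let $\Prim$ be the set of oriented prime closed geodesics that are concatenations of saddle connections, and let $\Prim(T)$ consist of those $\gamma\in\Prim$ of length $\ell(\gamma)<T$. Fix $x\in\mathcal X$. In the universal cover, write $\Len(x,T)$ for the length of the circle, and $\Vol(x,T)$ for the area of the ball, of radius $T$ about a lift of $x$. Colognese--Pollicott proved the following analogues of the asymptotics of Margulis in negative curvature.

\begin{theorem}[\cite{ColP20} and \cite{ColP21}, Theorems A and C]\label{thm:ColP}
There are $h=h(X)>0$ and $C_x>0$ such that, as $T\to\infty$,
\[
\#\Prim(T)\sim\frac{e^{hT}}{hT},\qquad \Len(x,T)\sim hC_xe^{hT},\qquad \Vol(x,T)\sim C_xe^{hT}.
\]
\end{theorem}

The proofs are Tauberian and give no rate. On a negatively curved surface, Pollicott--Sharp \cite{PS98} obtained exponentially small relative errors in the counts of closed geodesics and geodesic arcs. This cannot happen here: as Cantrell--Pollicott point out \cite[Section 1.2]{CP25}, the Poincar\'e series of $X$ has poles arbitrarily close to its critical line. For hyperbolic flows and finite metric graphs, a Diophantine condition on finitely many lengths gives a saving of a power of $T$ \cite{Dol98,PS01,KS17}. For translation surfaces we know of no published error estimate. This leaves the problem of finding the true size of the errors in Theorem \ref{thm:ColP}.

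\subsection*{Main result}
We solve this problem for almost every surface. With $\li(y)=\int_2^y dt/\log t$, define the relative errors
\[
E_1(T)=\frac{\#\Prim(T)}{\li(e^{hT})}-1,\qquad E_2(T)=\frac{\Len(x,T)}{hC_xe^{hT}}-1,\qquad E_3(T)=\frac{\Vol(x,T)}{C_xe^{hT}}-1.
\]

\begin{theorem}\label{thm:main}
Let $\mathcal H$ and $c$ be as in \eqref{eq:EM}. For Masur--Veech almost every $X\in\mathcal H$, every $x\in\mathcal X$ and $m=1,2,3$,
\[
\limsup_{T\to\infty}\frac{\log|E_m(T)|}{(\log T)^3}=-\frac{m\pi c}{12\,h(X)^2}.
\]
\end{theorem}

In particular, for almost every $X$ the estimate
\[
\#\Prim(T)=\li(e^{hT})+O\big(e^{hT-a(\log T)^3}\big)
\]
is true for all $a<\pi c/(12h^2)$ and false for all $a>\pi c/(12h^2)$.

No surface has an error of smaller order, and this order is attained almost everywhere along every Teichm\"uller geodesic. Write $g_t=\operatorname{diag}(e^t,e^{-t})$.

\begin{theorem}\label{thm:every}
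For every translation surface $X$ there is $\kappa(X)\in[0,\infty)$ such that
\[
\limsup_{T\to\infty}\frac{\log|E_m(T)|}{(\log T)^3}=-m\kappa(X)\qquad(m=1,2,3).
\]
Moreover, for every $X$ we have $\kappa(g_tX)>0$ for Lebesgue almost every $t\in\R$.
\end{theorem}

Our method does not determine $\kappa(X)$ for any individual surface. The same constant describes the zeros of
\[
\Delta(z)=\prod_{\gamma\in\Prim}\big(1-e^{-z\ell(\gamma)}\big),
\]
which extends holomorphically to $\re z>0$. The proofs give the following sharp zero-free region.

\begin{corollary}\label{cor:zeros}
For every $X$, as $\rho$ runs over the zeros of $\Delta$ with $\re\rho<h$,
\[
\liminf_{\re\rho\to h}\frac{\log|\im\rho|}{|\log(h-\re\rho)|^3}=\kappa(X).
\]
For almost every $X\in\mathcal H$ this number is $\pi c/(12h^2)$.
\end{corollary}

\subsection*{Outline of the proof}
Our starting point is the trace-class operator $A_z$ that Cantrell \cite{Can26} introduced to prove a local limit theorem for singularity visits. Its Fredholm determinant is $\Delta(z)$. The local limit theorem needs only bounded values of $\im z$, whereas we need estimates as $\im z\to\infty$. We show that, up to powers of $u$, a zero within $e^{-u}$ of the line $\re z=h$ corresponds to a number $q\ge1$ such that
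\begin{equation}\label{eq:intro}
\dist(q\ell(s),\Z)\le e^{-(u-h\ell(s))/2}\quad\text{for all saddle connections }s.
\end{equation}
For Dirichlet polynomials, this link between zeros and simultaneous approximation is developed in \cite{LvF13}. Such a zero has height about $q$, and it contributes about $q^{-m}$ to $E_m(T)$ until $T$ is about $e^u$.

The system \eqref{eq:intro} has $N\asymp u^2$ non-trivial conditions. The pigeonhole principle solves it with $\log q\le(\pi c/(12h^2)+o(1))u^3$. The main step is to show that there is typically no smaller solution. Here the lengths depend on only finitely many parameters, while $N\to\infty$. For fixed $N$ one would use the non-divergence estimate of Kleinbock--Margulis \cite{KM98,Kle08}. That estimate loses a factor at least exponential in $N$, and we can afford only $e^{o(\sqrt N)}$. We prove a version for simultaneous approximation (Theorem \ref{thm:nondiv}) which in our application loses $e^{O((\log N)^3)}$.

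Section \ref{sec:prelim} recalls the coding and the operator. Section \ref{sec:spectral} reduces the error terms to \eqref{eq:intro}. Section \ref{sec:nondiv}, which can be read on its own, proves the non-divergence estimate, and Section \ref{sec:deduce} applies it. The appendix contains two separation properties of holonomy vectors.

\subsection*{AI disclosure}
This paper, including its proofs, was produced by an AI system.

\section{Preliminaries: geometry and operators}\label{sec:prelim}
We write $f\ll g$ for $f=O(g)$, and $f\asymp g$ if $f\ll g\ll f$. Outside Section \ref{sec:nondiv}, implied constants may depend on $X$. We also write $y^+=\max(y,0)$.

\subsection{Translation surfaces}
Let $\SCon$ be the set of oriented saddle connections. Each $s\in\SCon$ runs from a singularity $s_-$ to a singularity $s_+$, and $\ell_*>0$ denotes the smallest value of $\ell(s)$. Write $s\rightsquigarrow s'$ if $s_+=s'_-$ and both angles between $s$ and $s'$ at this point are at least $\pi$. A saddle connection path is a finite sequence $s_1\rightsquigarrow\dots\rightsquigarrow s_n$, and it is closed if also $s_n\rightsquigarrow s_1$. The set $\Prim$ consists of the closed paths that are not proper powers, up to cyclic permutation.

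Fix a triangulation of $X$ by saddle connections with vertex set $\mathcal X$ (see \cite{Wri15}), and let $\mathcal T\subset\SCon$ be its finite set of oriented edges.

\begin{lemma}\label{lem:geo}
For every translation surface:
\begin{enumerate}[label=(\roman*)]
\item $\#\{s\in\SCon:\ell(s)\le R\}\ll R^2$;
\item the lengths $\ell(s)$, $s\in\SCon$, do not lie in a discrete subgroup of $\R$;
\item for each $s\in\SCon$ there are $e,e'\in\mathcal T$ with $e\rightsquigarrow s\rightsquigarrow e'$;
\item if $e_1,e_2\in\mathcal T$ leave a singularity in consecutive directions, then there is $e\in\mathcal T$ with $e\rightsquigarrow e_1$ and $e\rightsquigarrow e_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is due to Masur \cite{Mas90}, and (ii) follows from property (T3) in \cite[Section 6]{ColP20}. The circle of directions at a singularity has length at least $4\pi$, and $\mathcal T$ cuts it into arcs of length less than $\pi$. Given a closed arc of length less than $\pi$, possibly a point, the directions at distance at least $\pi$ from it form an arc of length greater than $\pi$. This second arc contains the direction of an edge, which proves (iii) and (iv).
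\end{proof}

\begin{definition}\label{def:kappa}
For $q\in\R$ and $u>0$ set
\[
W(q)=\sup_{s\in\SCon}e^{-h\ell(s)}\dist(q\ell(s),\Z)^2,\qquad q_X(u)=\min\{q\ge1:W(q)\le e^{-u}\},
\]
and let
\[
\kappa(X)=\liminf_{u\to\infty}\frac{\log q_X(u)}{u^3}.
\]
\end{definition}

The function $W$ is even and continuous, and $W(q)>0$ for $q\ne0$ by Lemma \ref{lem:geo}(ii). The next lemma shows that $q_X(u)$ exists. Since $q_X$ is non-decreasing, the lower limit may be taken over integers $u$.

\begin{lemma}\label{lem:dirichlet}
Let $\Sigma_X(u)=\frac14\sum_{v\in\Hol(X)}(u-h|v|)^+$. Then $\log q_X(u)\le\Sigma_X(u)+O(u^2)$, and $\kappa(X)<\infty$. If \eqref{eq:EM} holds, then $\Sigma_X(u)\sim\pi cu^3/(12h^2)$.
\end{lemma}
\begin{proof}
Choose one vector $v$ from each pair $\pm v\in\Hol(X)$ with $h|v|<u$, and put $n_v=\lceil e^{(u-h|v|)/2}\rceil$. By the pigeonhole principle there is an integer $1\le q\le\prod_vn_v$ with $\dist(q|v|,\Z)\le1/n_v$ for all these $v$. Then $W(q)\le e^{-u}$, and Lemma \ref{lem:geo}(i) gives the first claim. The other two follow from
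\[
\Sigma_X(u)=\frac h4\int_0^{u/h}\#\{v\in\Hol(X):|v|\le R\}\,dR.\qedhere
\]
\end{proof}

\subsection{Functional analysis}
For $\re z>0$, Cantrell's operator on $\ell^2(\SCon)$ has matrix
\[
A_z(s,s')=\mathbf 1_{\{s\rightsquigarrow s'\}}\,e^{-z(\ell(s)+\ell(s'))/2}.
\]
We use the following properties.

\begin{proposition}[{\cite[Section 3]{Can26}}]\label{prop:cantrell}
The map $z\mapsto A_z$ is holomorphic on $\re z>0$ with values in the trace-class operators. The trace of $A_z^n$ is the sum of $e^{-z\ell(w)}$ over closed paths $w$ made of $n$ saddle connections. The operator $A_h$ has spectral radius $1$, and $1$ is an algebraically simple eigenvalue, with strictly positive right and left eigenvectors $\rv,\lv\in\ell^2(\SCon)$.
\end{proposition}

The trace norm $\|\cdot\|_1$ of a matrix is at most the sum of the moduli of its entries. Hence $A_z$ and each of its $z$-derivatives are bounded in trace norm on $\re z\ge h/2$. For $\re z>h$ we have $|A_z|\le e^{-(\re z-h)\ell_*}A_h$ entrywise, so $A_z$ has spectral radius less than $1$. The trace formula then gives $\Delta(z)=\det(I-A_z)$, which continues $\Delta$ to $\re z>0$. Its zeros are the points where $I-A_z$ is not invertible \cite[Chapter 3]{Sim05}.

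Normalise so that $\langle\rv,\lv\rangle=1$. The eigenvector equations give
\begin{equation}\label{eq:eigen}
\rv(s)\asymp e^{-h\ell(s)/2}\asymp\lv(s).
\end{equation}
Here the upper bounds come from the Cauchy--Schwarz inequality and the lower bounds from Lemma \ref{lem:geo}(iii). Put $p(s,s')=\lv(s)A_h(s,s')\rv(s')$. Both marginals of $p$ equal $p(s):=\lv(s)\rv(s)\asymp e^{-h\ell(s)}$, and $p(s,s')\asymp p(s)p(s')$ whenever $s\rightsquigarrow s'$.

By perturbation theory \cite[Chapter VII]{Kato}, each operator $A$ in a norm neighbourhood $\mathcal N$ of $A_h$ has a simple eigenvalue $\lambda(A)$ near $1$. It is holomorphic in $A$, and
\begin{equation}\label{eq:perturb}
\lambda(A)=1+\langle(A-A_h)\rv,\lv\rangle+O(\|A-A_h\|^2).
\end{equation}
Moreover $(1-\lambda(A))(I-A)^{-1}$ extends holomorphically to $\mathcal N$, and its value at $A_h$ is the projection $\langle\cdot,\lv\rangle\rv$. Since $\mu:=-\langle A_h'\rv,\lv\rangle>0$, the function $1-\lambda(A_z)$ has a simple zero at $h$.

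We study two Dirichlet series with non-negative coefficients:
\begin{equation}\label{eq:series}
\sum_{\gamma\in\Prim}\sum_{n\ge1}\ell(\gamma)e^{-nz\ell(\gamma)}\qquad\text{and}\qquad 2\pi\sum_{w}k(w_+)e^{-z\ell(w)}.
\end{equation}
In the second, $w$ runs over the saddle connection paths starting at $x$, and $w_+$ is the endpoint of $w$. Both converge for $\re z>h$ and have the form
\[
\Phi(z)=\tr\big((I-A_z)^{-1}B_z\big).
\]
For the first series $B_z=-A_z'$. For the second,
\[
B_z(s,s')=2\pi k(s_+)\mathbf 1_{\{s'_-=x\}}\,e^{-z(\ell(s)+\ell(s'))/2}.
\]
From now on $\Phi$ denotes either series. It is meromorphic on $\re z>0$, and it has a simple pole at $h$ with residue $R_0=\langle B_h\rv,\lv\rangle/\mu>0$. For the first series $R_0=1$.

\section{Spectral data at high frequency}\label{sec:spectral}
We begin with a zero-free region. This is a quantitative form of the Wielandt-type argument in \cite[Section 3]{Can26}. The device of traversing a saddle connection in both directions appears in \cite[Section 6]{ColP20}.

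\begin{lemma}\label{lem:free}
There is $c_0>0$ such that, if $\tau\in\R\setminus\{0\}$ and $|z-h-i\tau|\le c_0W(\tau/\pi)$, then $\Delta(z)\ne0$ and $\Phi(z)\ll W(\tau/\pi)^{-1}$.
\end{lemma}
\begin{proof}
Let $\phi\in\ell^2(\SCon)$ and write $\phi(s)=\rv(s)e^{i\tau\ell(s)/2}\xi(s)$. By \eqref{eq:eigen}, $\|\phi\|^2\asymp\sum_sp(s)|\xi(s)|^2$. Expanding the square gives
\begin{align*}
\mathcal E&:=\sum_{s,s'}p(s,s')\big|e^{i\tau\ell(s)}\xi(s)-\xi(s')\big|^2\\
&=2\re\big\langle(I-A_{h+i\tau})\phi,(\lv/\rv)\phi\big\rangle\ll\|(I-A_{h+i\tau})\phi\|\,\|\phi\|.
\end{align*}
For each $y\in\mathcal X$, let $\alpha(y)$ be the value of $\xi$ on a fixed edge of $\mathcal T$ leaving $y$. We go around $y$ using Lemma \ref{lem:geo}(iv), and then use that each edge has a successor in $\mathcal T$. This gives
\[
|\xi(e)-\alpha(e_-)|^2\ll\mathcal E\quad\text{and}\quad|\exp(i\tau\ell(e))\xi(e)-\alpha(e_+)|^2\ll\mathcal E\qquad(e\in\mathcal T).
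\]
Every $s\in\SCon$ has a predecessor and a successor in $\mathcal T$, and the corresponding terms of $\mathcal E$ have weight comparable to $p(s)$. Hence
\[
\sum_sp(s)|\xi(s)-\alpha(s_-)|^2\ll\mathcal E\quad\text{and}\quad\sum_sp(s)|e^{i\tau\ell(s)}\xi(s)-\alpha(s_+)|^2\ll\mathcal E.
\]
In particular,
\begin{equation}\label{eq:phase}
p(s)\,|e^{i\tau\ell(s)}\alpha(s_-)-\alpha(s_+)|^2\ll\mathcal E\qquad(s\in\SCon).
\end{equation}
Applied to the edges of the triangulation, \eqref{eq:phase} shows that the numbers $|\alpha(y)|$ differ by $O(\sqrt{\mathcal E})$. Therefore $\|\phi\|^2\ll|\alpha(y)|^2+\mathcal E$ for every $y$. Applied to $s$ and to its reverse, \eqref{eq:phase} gives $p(s)|e^{2i\tau\ell(s)}-1|^2|\alpha(s_-)|^2\ll\mathcal E$. Combining these two bounds and taking the supremum over $s$, we get $W(\tau/\pi)\|\phi\|^2\ll\mathcal E$.

Thus $\|(I-A_{h+i\tau})\phi\|\gg W(\tau/\pi)\|\phi\|$. As $A_{h+i\tau}$ is compact, $I-A_{h+i\tau}$ has an inverse, of norm $O(W(\tau/\pi)^{-1})$. Since $A_z'$ is bounded, a Neumann series extends this bound to the stated disc. Finally, $\|B_z\|_1$ is bounded there.
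\end{proof}

In particular, $h$ is the only zero of $\Delta$ in $\re z\ge h$. We now construct zeros close to this half-plane.

\begin{lemma}\label{lem:pole}
There is $r_0\in(0,1)$ such that the following holds for all large $u$, with $\tau=4\pi q_X(u)$. The function $\Delta$ has a zero $\rho$ with
\[
|\rho-h-i\tau|\ll u^3e^{-u/2}\qquad\text{and}\qquad0<h-\re\rho\ll u^6e^{-u}.
\]
On the disc $|z-h-i\tau|\le r_0$ we have $\Phi(z)=R_u/(z-\rho)+O(1)$, where the remainder is holomorphic and $R_u\to R_0$ as $u\to\infty$.
\end{lemma}
\begin{proof}
Choose $\theta_s\in[-\pi,\pi]$ congruent to $\tau\ell(s)/2$ modulo $2\pi$. Then $|\theta_s|\ll\min(1,e^{(h\ell(s)-u)/2})$, so Lemma \ref{lem:geo}(i) gives
\begin{equation}\label{eq:theta}
\sum_s(1+\ell(s))e^{-h\ell(s)/2}|\theta_s|\ll\eta:=u^3e^{-u/2}.
\end{equation}
Replacing $z$ by $z+i\tau$ multiplies the $(s,s')$ entries of $A_z$ and $B_z$ by $e^{-i(\theta_s+\theta_{s'})}$. By dominated convergence, $A_{z+i\tau}\to A_z$ and $B_{z+i\tau}\to B_z$ in trace norm as $u\to\infty$, uniformly on $\re z\ge h/2$.

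Fix $r_0<\min(1,h/2)$ so small that, on the disc $|z-h|\le r_0$, we have $A_z\in\mathcal N$ and $1-\lambda(A_z)$ vanishes only at $h$. By Hurwitz's theorem, $1-\lambda(A_{z+i\tau})$ has exactly one zero $h+\omega$ in this disc. It is simple, and $\omega\to0$. Put $\rho=h+\omega+i\tau$. On the boundary circle $\Phi(z+i\tau)\to\Phi(z)$ uniformly. The statement about $\Phi$ now follows from the residue theorem and the maximum principle.

By \eqref{eq:theta}, both $A_{h+i\tau}-A_h$ and $A'_{h+i\tau}-A'_h$ have norm $O(\eta)$. So \eqref{eq:perturb} and the equation $\lambda(A_\rho)=1$ give
\[
\mu\omega=\sum_{s,s'}p(s,s')\big(e^{-i(\theta_s+\theta_{s'})}-1\big)+O(\eta^2+|\omega|^2).
\]
The sum is $O(\eta)$, and its real part is $O(\sum_sp(s)\theta_s^2)=O(\eta^2)$. Hence $\omega\ll\eta$ and $\re\omega\ll\eta^2$. Finally $\re\rho<h$, because $\Delta(\rho)=0$ and $\rho\ne h$.
\end{proof}

The two lemmas identify the size of the error terms.

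\begin{proposition}\label{prop:error}
For every translation surface and $m=1,2,3$,
\[
\limsup_{T\to\infty}\frac{\log|E_m(T)|}{(\log T)^3}=-m\kappa(X).
\]
\end{proposition}
\begin{proof}
Write $\kappa=\kappa(X)$. Let $\psi_1(T)$ be the sum of the coefficients of $\Phi$ over exponents less than $T$, and put
\[
\psi_{m+1}(T)=\int_0^T\psi_m(y)\,dy,\qquad\Theta_m(T)=\psi_m(T)-R_0h^{-m}e^{hT}.
\]
The Laplace transform of $\psi_m$ is $z^{-m}\Phi(z)$. We first prove the proposition with $e^{-hT}\Theta_m(T)$ in place of $E_m(T)$.

\medskip
\textit{Upper bound.}
Since $\psi_1(T)\le e^{hT+1}\Phi(h+1/T)\ll Te^{hT}$, we may assume $\kappa>0$. Fix $0<a<b<\kappa$ and $\theta\in(0,1)$ with $b<\kappa\theta^3$. For large $T$ put
\[
\delta=e^{-a(\log T)^3},\qquad Q=e^{b(\log T)^3}.
\]
Then $Q<q_X(\theta\log T)$, so $W(\tau/\pi)>T^{-\theta}$ for $\pi\le|\tau|\le Q$. Consider the rectangle
\[
h-c_0T^{-\theta}\le\re z\le h+1/T,\qquad|\im z|\le Q.
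\]
By Lemma \ref{lem:free}, and by compactness for $|\im z|\le\pi$, the only pole of $\Phi$ in this rectangle is $h$, and $\Phi\ll T$ on its boundary. Also $|\Phi|\le\Phi(h+1/T)\ll T$ on the whole line $\re z=h+1/T$.

Let $\chi\ge0$ be smooth, even and supported in $[-1,1]$, with integral $1$. Put $\widehat\chi(z)=\int e^{zy}\chi(y)\,dy$, and for a function $f$ put $f^\delta(S)=\int f(S+\delta y)\chi(y)\,dy$. Then
\[
\psi_m^\delta(S)=\frac1{2\pi i}\int_{\re z=h+1/T}\Phi(z)\widehat\chi(\delta z)e^{zS}\,\frac{dz}{z^m}.
\]
Move the part with $|\im z|\le Q$ to the other three sides of the rectangle. The residue at $h$ is the smoothed main term. On the contour $\widehat\chi(\delta z)\ll_n(1+\delta|\im z|)^{-n}$ for every $n$. Taking $n\ge4a/(b-a)$, we obtain for $|S-T|\le2$ that
\[
\Theta_m^\delta(S)\ll Te^{hT}\big(Qe^{-c_0T^{1-\theta}}+(\delta Q)^{-n}\big)\ll\delta^3e^{hT}.
\]
Since $\psi_1^\delta(S-\delta)\le\psi_1(S)\le\psi_1^\delta(S+\delta)$, it follows that $\Theta_1(S)\ll\delta e^{hT}$ for $|S-T|\le1$. Now $\Theta_{m+1}$ is a primitive of $\Theta_m$, and $\chi$ is even. So Taylor's formula gives $\Theta_m(T)-\Theta_m^\delta(T)\ll\delta^me^{hT}$ for $m=2,3$. Hence $\Theta_m(T)\ll\delta^me^{hT}$ for $m=1,2,3$, and we let $a\to\kappa$.

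\medskip
\textit{Lower bound.}
Suppose that $a>0$ and $\Theta_m(T)\ll e^{hT-a(\log T)^3}$ for $T\ge1$. We must show that $a\le m\kappa$. For $\re z>h$ let
\[
\mathcal L(z)=\int_0^\infty e^{-zT}\Theta_m(T)\,dT=\frac{\Phi(z)}{z^m}-\frac{R_0}{h^m(z-h)}.
\]
Take $u$ large and $n=\lfloor3au^2\rfloor-2$. For $y\ge0$, convexity gives $y^3\ge u^3+3u^2(y-u)$, and so $(n+1)y-ay^3\le2au^3-y$. Substituting $T=e^y$, we get
\begin{equation}\label{eq:derupper}
\mathcal L^{(n)}(z)\ll1+\int_0^\infty e^{(n+1)y-ay^3}\,dy\ll e^{2au^3}\qquad(\re z>h).
\end{equation}
Let $\tau$ and $\rho$ be as in Lemma \ref{lem:pole}, and put $z_0=h+e^{-u}+i\im\rho$. Then $|z_0-\rho|\le u^7e^{-u}$. On the disc of that lemma, $z^{-m}\Phi(z)$ is $R_u\rho^{-m}/(z-\rho)$ plus a holomorphic function of size $O(\tau^{-m})$. Also $|z_0-h|^{-n-1}\ll\tau^{-m}$. By Cauchy's estimate,
\[
\frac{|\mathcal L^{(n)}(z_0)|}{n!}\ge\frac{|R_u|}{|\rho|^m|z_0-\rho|^{n+1}}-O\big(\tau^{-m}(2/r_0)^n\big)\gg\tau^{-m}(u^{-7}e^u)^n.
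\]
Comparing with \eqref{eq:derupper} gives $m\log q_X(u)\ge au^3-O(u^2\log u)$. Hence $a\le m\kappa$.

\medskip
\textit{Passing to the counting functions.}
For the second series in \eqref{eq:series}, the decomposition of a ball into Euclidean sectors gives
\[
\Len(x,T)=2\pi(k(x)+1)T+\psi_2(T),\qquad\Vol(x,T)=\pi(k(x)+1)T^2+\psi_3(T);
\]
see \cite[Lemma 3.1]{ColP21} and \cite[Section 6]{ColP20}. Thus $C_x=R_0/h^3$, and the cases $m=2,3$ follow.

For the first series, put $\vartheta(T)=\sum_{\gamma\in\Prim(T)}\ell(\gamma)$. Then $\psi_1(T)=\sum_{n\ge1}\vartheta(T/n)=\vartheta(T)+O(T^2e^{hT/2})$, and
\[
d\big(\vartheta(T)-e^{hT}/h\big)=T\,d\big(\#\Prim(T)-\li(e^{hT})\big).
\]
By integration by parts, a bound $O(e^{hT-a(\log T)^3})$ with $a\ge0$ for either bracket implies the same bound for the other, up to a factor $T$. Powers of $T$ do not affect the upper limit, so the case $m=1$ follows.
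\end{proof}

\section{A non-divergence estimate in high dimension}\label{sec:nondiv}
Let $\Lambda\subset\R^N$ be a lattice. A subspace $V$ is \emph{rational} if it is spanned by vectors of $\Lambda$. Its height $H(V)$ is the covolume of $\Lambda\cap V$ in $V$, with $H(0)=1$. Given a curve $F:[0,1]\to\R^N$ and $\varepsilon>0$, put
\[
d_V(t)=\big(\dist(F(t),V)^2+\varepsilon^2\big)^{1/2}.
\]

\begin{theorem}\label{thm:nondiv}
There is an absolute constant $C_0$ with the following property. Let $P\ge100$ be an integer and let $1\le N\le P$. Let $F$ be a polynomial map of degree at most $P$, with $|F|\le e^P\varepsilon$ on $[0,1]$. Suppose that every rational subspace $V$, including $0$ and $\R^N$, satisfies
\[
H(V)\ge1\qquad\text{and}\qquad H(V)\sup_Id_V\ge1
\]
for all intervals $I\subset[0,1]$ of length $P^{-40}$. Then, for all $t\in[0,1]$ outside a set of measure at most $1/P$, every non-zero rational subspace $V$ satisfies
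\[
H(V)\,d_V(t)\ge\exp\big(-C_0(\log P)^3\dim V\big).
\]
\end{theorem}

As in \cite{KM98}, we protect a point $t$ by a flag of rational subspaces, built while zooming in on $t$. There are two new points. First, we add a subspace to the flag earlier when its dimension is far from those already present. Second, we show that for the subspaces that matter, $\log(H(V)\sup d_V)$ can then at most halve from one scale to the next.

Throughout this section the hypotheses of Theorem \ref{thm:nondiv} are in force. Put
\[
L=P^{20},\qquad M=100\log L,\qquad D_V(t)=\log\big(H(V)d_V(t)\big),\qquad D_V(I)=\sup_{t\in I}D_V(t).
\]
The intervals of level $i\ge0$ are the intervals $[nL^{-i},(n+1)L^{-i}]\subset[0,1]$ with $n\in\Z$. Each has $L$ children, of level $i+1$.

\subsection{Reduced subspaces}
For every inner product on $\R^N$, covolumes of rational subspaces satisfy
\begin{equation}\label{eq:height}
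H(U\cap V)H(U+V)\le H(U)H(V);
\end{equation}
see \cite[Lemma 5.6]{EMM98}. Consider the positive definite form $|y|^2-\langle y,F(t)\rangle^2/d_0(t)^2$. The covolume of $V$ for this form is $H(V)d_V(t)/d_0(t)$. Hence
\begin{equation}\label{eq:submod}
D_{U\cap V}(t)+D_{U+V}(t)\le D_U(t)+D_V(t).
\end{equation}
This holds for every value of $\varepsilon>0$.

Call a rational subspace $V$ \emph{reduced} if $H(V')\ge H(V)$ for all rational $V'\supset V$. This is in the spirit of the canonical filtration of a lattice \cite{Gra84}. Both $0$ and $\R^N$ are reduced.

\begin{lemma}\label{lem:reduced}
The intersection of two reduced subspaces is reduced. If $V$ is rational and $V_+\supset V$ is reduced, then there is a reduced $\overline V$ with $V\subset\overline V\subset V_+$ and $D_{\overline V}(t)\le D_V(t)$ for all $t$.
\end{lemma}
\begin{proof}
If $U$ is reduced, then \eqref{eq:height} gives $H(Y\cap U)\le H(Y)$ for every rational $Y$. So if $U,U'$ are reduced and $Y\supset U\cap U'$, then $H(U\cap U')=H(Y\cap U\cap U')\le H(Y)$. This is the first claim.

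Only finitely many rational subspaces have height below a given bound, so we can choose $Y\supset V$ of least height. It is reduced. Then $\overline V=Y\cap V_+$ is reduced, $H(\overline V)\le H(Y)\le H(V)$, and $d_{\overline V}\le d_V$.
\end{proof}

\subsection{Order of contact}
Fix a subspace $U$. Away from the zeros of some Wronskians, a subspace $V\supset U$ cannot have contact of order greater than $\dim(V/U)$ with the curve. The next lemma is a quantitative form of this classical fact. The exceptional intervals do not depend on $V$.

\begin{lemma}\label{lem:contact}
Let $U$ be rational and let $J$ be an interval of some level. All but at most $6P^{12}$ children $I$ of $J$ have the following two properties.
\begin{enumerate}[label=(\roman*)]
\item $D_V(I)-D_V(I')\le2+2\dim(V/U)\log L$ for every rational $V\supset U$ and every child $I'$ of $I$.
\item $D_U(I)-D_U(t)\le2$ for every $t\in I$.
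\end{enumerate}
\end{lemma}
We call such a child \emph{$U$-regular}.

\begin{proof}
Let $f$ be the orthogonal projection of $F$ to $U^\perp$. If $f\equiv0$ there is nothing to prove. Otherwise put
\[
G_0=1,\qquad G_j=|f\wedge f'\wedge\dots\wedge f^{(j-1)}|^2,
\]
and let $r\le N$ be the largest index with $G_r\not\equiv0$. The polynomials $G_1,\dots,G_r$ have degree at most $2P^2$, so together they have at most $2P^3$ complex zeros. Discard each child $I$ that lies within $P^9|I|$ of one of these zeros. At most $6P^{12}$ children are discarded.

Let $I$ be a remaining child. Rescale the variable so that $|I|=1$; this multiplies each $G_j$ by a constant. Let $\widetilde I$ be the concentric interval of length $P^6$. On $\widetilde I$ we have $|G_j'/G_j|\le4P^{-7}$ for $j\le r$, so $G_j$ varies there by a factor of at most $e^{4/P}<1.05$.

On $\widetilde I$, let $f_1,\dots,f_r$ be the Gram--Schmidt orthogonalisation of $f,f',\dots,f^{(r-1)}$, without normalisation. Put $f_j=0$ for $j>r$. For $j\le r$ we have $|f_j|^2=G_j/G_{j-1}$, and by Cramer's rule $G_{j-1}f_j$ is a polynomial of degree at most $2P^2$. Markov's inequality states that $\sup_K|g'|\le2n^2|K|^{-1}\sup_K|g|$ for a polynomial $g$ of degree $n$ on an interval $K$. It extends to vector-valued $g$ by composing with linear functionals. Hence, for every linear map $\Pi$ and every interval $K\subset\widetilde I$,
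\begin{equation}\label{eq:markov}
\sup_K|\Pi f_j'|\le\frac{9P^4}{|K|}\sup_K|\Pi f_j|.
\end{equation}
Taking $K=\widetilde I$ and $\Pi$ the identity gives $|f_j'|\le|f_j|/P$ on $\widetilde I$. For $j\le r$ we can write $f_j'=f_{j+1}+\sum_{i\le j}c_{ij}f_i$. By orthogonality, $|f_{j+1}|\le|f_j|/P$, and then $|c_{ij}|\le|f_j'|/|f_i|\le1/P$.

Now let $V\supset U$ and $d=\dim(V/U)$. Let $\Pi$ be the orthogonal projection to $V^\perp$, and put $\phi_j=\Pi f_j$. Then $|\phi_1|=\dist(F,V)$. Since $r\le P$, we have for all $j$ that
\begin{equation}\label{eq:ode}
|\phi_j'-\phi_{j+1}|\le\max_{i\le j}|\phi_i|.
\end{equation}
Put $\nu=\max_{j\le d+1}|\phi_j|$. We claim that $|\phi_{d+2}|\le\nu$ at each point. This is clear if $d+2>r$. Otherwise the vectors $f_j/|f_j|$, $j\le d+1$, are orthonormal in $U^\perp$, and the kernel of $\Pi$ on $U^\perp$ has dimension $d$. So $\sum_{j\le d+1}|\phi_j|^2/|f_j|^2\ge1$. For some $j\le d+1$ we then have $|\phi_j|\ge P^{-1/2}|f_j|\ge|f_{d+2}|\ge|\phi_{d+2}|$, which proves the claim.

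By \eqref{eq:ode} and the claim, $|\phi_j'|\le2\nu$ for $j\le d+1$. Gr\"onwall's inequality gives $\sup_I\nu\le e^2\inf_I\nu$. For $V=U$ we have $\nu=\dist(F,U)$, and (ii) follows. For a child $I'$ of $I$, \eqref{eq:markov} and \eqref{eq:ode} give
\[
\sup_{I'}|\phi_{j+1}|\le(9P^4L+1)\max_{i\le j}\sup_{I'}|\phi_i|\le L^2\max_{i\le j}\sup_{I'}|\phi_i|.
\]
Therefore $\sup_I|\phi_1|\le e^2\sup_{I'}\nu\le e^2L^{2d}\sup_{I'}|\phi_1|$, which implies (i).
\end{proof}

\subsection{Flags}
By a \emph{flag} we mean a chain $\Fl$ of reduced subspaces that contains $0$ and $\R^N$. A subspace $V$ is \emph{compatible} with $\Fl$ if $\Fl\cup\{V\}$ is a chain. In that case we put
\[
\gap_\Fl(V)=\min_{V'\in\Fl}|\dim V-\dim V'|.
\]
We attach a flag $\Fl(J)$ to each interval $J$ of each level. Start with the flag of the parent of $J$, or with $\{0,\R^N\}$ if $J=[0,1]$. As long as there is a reduced $V$, compatible with the current flag $\Fl$ and not in it, such that
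\begin{equation}\label{eq:insert}
D_V(J)<M\gap_\Fl(V),
\end{equation}
add one such $V$ to the flag. Let $\Fl(J)$ be the flag at which this process stops. Then
\begin{equation}\label{eq:stop}
D_V(J)\ge M\gap_{\Fl(J)}(V)\ge M
\end{equation}
for every reduced $V\notin\Fl(J)$ that is compatible with $\Fl(J)$.

There are infinitely many compatible subspaces. The next lemma lets us control all of them by applying Lemma \ref{lem:contact} to a short list.

\begin{lemma}\label{lem:list}
For each $J$ there is a set $\mathcal U(J)\supset\Fl(J)$ of at most $2P^3$ rational subspaces with the following property. If $V$ is reduced and compatible with $\Fl(J)$, and $D_V(J)\ge M$, then $V$ contains some $U\in\mathcal U(J)$ with
\[
\dim(V/U)\le12D_V(J)/M.
\]
\end{lemma}
\begin{proof}
Take consecutive members $V_-\subset V_+$ of $\Fl(J)$, an integer $r\in[1,N]$ and an integer $b\in[\log\varepsilon,\log\varepsilon+P+2]$. Let $\mathcal V$ be the family of reduced subspaces $V'$ such that
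\[
V_-\subset V'\subset V_+,\qquad\dim(V_+/V')\le r,\qquad\sup_Jd_{V'}\le e^b.
\]
Let $\mathcal U(J)$ consist of $\Fl(J)$ and the intersections $\bigcap_{V'\in\mathcal V}V'$, one for each such non-empty family. It has at most $P+1+P^2(P+3)\le2P^3$ elements.

Let $V$ be as in the statement. If $V\in\Fl(J)$, take $U=V$. Otherwise $V$ lies strictly between consecutive members $V_-\subset V_+$. Put $y=D_V(J)$ and $r=\lceil2y/M\rceil\le3y/M$. If $\dim(V/V_-)\le4r$, take $U=V_-$.

Suppose that $\dim(V/V_-)>4r$. By \eqref{eq:stop} the gap of $V$ is at most $r$, so $\dim(V_+/V)\le r$. Hence $V$ belongs to the family $\mathcal V$ with $b=\lceil\log\sup_Jd_V\rceil$. Let $U$ be the intersection of this family. It suffices to show that $\dim(V_+/U)\le r$. Choose a chain
\[
V=U_1\supsetneq U_2\supsetneq\dots\supsetneq U_n=U,\qquad U_{j+1}=U_j\cap V_j,\quad V_j\in\mathcal V.
\]
Here $n\le N$. Each $U_j$ is reduced by Lemma \ref{lem:reduced}, and is compatible with $\Fl(J)$.

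Let $D^*$ be defined like $D$, but with $\varepsilon^*=\sqrt Ne^b\ge\varepsilon$ in place of $\varepsilon$. For $t\in J$ and $V'\in\mathcal V$ we have
\[
D^*_{V'}(t)\le\log(H(V')\varepsilon^*)+\frac1{2N}.
\]
Since $V_j$ is reduced, $D^*_{U_j+V_j}(t)\ge\log(H(V_j)\varepsilon^*)$. So \eqref{eq:submod} gives $D^*_{U_{j+1}}(t)\le D^*_{U_j}(t)+1/(2N)$. Summing, we obtain
\begin{equation}\label{eq:Uj}
D_{U_j}(J)\le D^*_{U_j}(J)\le\log(H(V)\varepsilon^*)+\tfrac12\le y+\tfrac32+\tfrac12\log N\le2y.
\end{equation}
We now show by induction that $\dim(V_+/U_j)\le r$. This holds for $j=1$. If it holds for $j$, then $\dim(V_+/U_{j+1})\le2r$, and so $\dim(U_{j+1}/V_-)>2r$. Thus $U_{j+1}\notin\Fl(J)$ and its gap is $\dim(V_+/U_{j+1})$. By \eqref{eq:stop} and \eqref{eq:Uj}, this gap is at most $2y/M\le r$.
\end{proof}

\begin{proposition}\label{prop:round}
Suppose in addition that $D_V(I)\ge M(1+\dim V)$ for all rational $V$ and all intervals $I$ of level $2$. Let $k(t)$ be the largest dimension of a rational $V$ with $D_V(t)<M\dim V$, or $0$ if there is none. Then, for all $t$ outside a set of measure at most $P^{-3}$, every rational $V$ satisfies
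\[
D_V(t)\ge-M(1+\log N)\,k(t).
\]
\end{proposition}
\begin{proof}
For each interval $J$ of level at most $P$, remove the children that fail to be $U$-regular for some $U\in\mathcal U(J)$. The total measure removed is at most $(P+1)\cdot2P^3\cdot6P^{12}/L\le P^{-3}$. Let $t$ be a remaining point, and choose intervals $I_0\supset\dots\supset I_{P+1}\ni t$ with $I_i$ of level $i$. Put $\Fl=\Fl(I_P)$.

\medskip
\textit{Compatible subspaces.}
We claim that $D_V(t)\ge0$ for every rational $V$ compatible with $\Fl$. By Lemma \ref{lem:reduced} we may assume that $V$ is reduced. Note that $V$ is compatible with $\Fl(I_i)$ for all $i\le P$. The sequence $y_i=D_V(I_i)$ is non-increasing, and $y_2\ge M(1+\dim V)$.

Since $0\in\mathcal U(I_0)$, the interval $I_1$ is $0$-regular. So $y_1-y_2\le2+2\dim V\log L\le y_2$, that is, $y_2\ge y_1/2$. Now let $1\le i\le P-1$, and suppose that $y_i\ge M$ and $y_{i+1}\ge y_i/2$. Lemma \ref{lem:list} gives $U\in\mathcal U(I_i)$ with $U\subset V$ and $\dim(V/U)\le12y_i/M$. As $I_{i+1}$ is $U$-regular,
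\[
y_{i+1}-y_{i+2}\le2+\frac{24\log L}{M}\,y_i\le\frac{y_i}4\le\frac{y_{i+1}}2.
\]
By induction, $y_{i+2}\ge y_{i+1}/2\ge y_i/4$ whenever $1\le i\le P-1$ and $y_i\ge M$.

Suppose that $y_n<M$ for some $n\le P$, and take the least such $n$. Then $n\ge3$ and $y_{n+1}\ge y_{n-1}/4\ge M/4$. By \eqref{eq:stop}, $V\in\Fl(I_n)\subset\mathcal U(I_n)$. So $I_{n+1}$ is $V$-regular, and $D_V(t)\ge M/4-2>0$.

Suppose instead that $y_P\ge M$. By Markov's inequality, $F$ varies by at most $2P^2e^PL^{-P}\varepsilon\le\varepsilon$ on $I_P$. Since $d_V\ge\varepsilon$, we get $D_V(t)\ge M-\log2>0$. This proves the claim.

\medskip
\textit{General subspaces.}
Write $\Fl$ as $0=V_0\subset\dots\subset V_l=\R^N$, and let $V$ be rational. The subspaces $Y_j=(V\cap V_j)+V_{j-1}$ are compatible with $\Fl$. By \eqref{eq:submod} and the claim,
\[
D_{V\cap V_j}(t)\ge D_{V\cap V_{j-1}}(t)+D_{Y_j}(t)-D_{V_{j-1}}(t)\ge D_{V\cap V_{j-1}}(t)-D_{V_{j-1}}(t).
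\]
Also $D_{V\cap V_1}(t)=D_{Y_1}(t)\ge0$. Summing over $2\le j\le l$ and using \eqref{eq:insert}, we find
\[
D_V(t)\ge-\sum_{0<j<l}D_{V_j}(t)\ge-M\sum_{0<j<l}\gamma_j,
\]
where $\gamma_j$ is the gap of $V_j$ at the moment it was added to the flag.

For $0<j<l$ we have $D_{V_j}(t)<M\gamma_j\le M\dim V_j$, so $\dim V_j\le k(t)$. The subspaces $V_j$ with $\gamma_j\ge r$ have dimensions at least $r$ apart from each other and from $0$. There are therefore at most $k(t)/r$ of them. Summing over $1\le r\le N$ gives $\sum_j\gamma_j\le(1+\log N)k(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondiv}]
Put $\beta=M+2M(1+\log N)$ and $n_0=\lfloor\log_2N\rfloor+1$. For $0\le n\le n_0$, replace $(\Lambda,F,\varepsilon)$ by $(e^{M+n\beta}\Lambda,e^MF,e^M\varepsilon)$. This changes $D_V$ into
\[
D^{[n]}_V=D_V+M+(M+n\beta)\dim V.
\]
Since $L^{-2}=P^{-40}$, Proposition \ref{prop:round} applies for each $n$. The exceptional sets have total measure at most $1/P$. Let $t$ lie outside them, and let $k_n$ be the corresponding values of $k(t)$.

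If $n<n_0$ and $k_{n+1}>0$, then some $V$ of dimension $k_{n+1}$ has $D_V^{[n+1]}(t)<Mk_{n+1}$. Hence
\[
-M(1+\log N)k_n\le D_V^{[n]}(t)<(M-\beta)k_{n+1}=-2M(1+\log N)k_{n+1}.
\]
So $k_{n+1}\le k_n/2$ in all cases, and $k_{n_0}=0$. Proposition \ref{prop:round} now gives $D_V^{[n_0]}(t)\ge0$ for every rational $V$. The theorem follows, because $2M+n_0\beta=O((\log P)^3)$.
\end{proof}

\section{Deducing the main theorems}\label{sec:deduce}
We apply Theorem \ref{thm:nondiv} to the lengths of saddle connections along a Teichm\"uller geodesic. For $v=(x,y)$ and $v'=(x',y')$ in $\R^2$ put
\[
[v,v']=x^2y'^2-x'^2y^2.
\]
Let $t_0=\frac14\log2$ and $h_t=h(g_tX)$. The map $g_t$ preserves the relation $\rightsquigarrow$ and changes lengths by a factor of at most $e^{|t|}$. Hence $|\log h_t-\log h_{t'}|\le|t-t'|$.

\begin{proposition}\label{prop:dioph}
Let $X$ be a translation surface and $B\ge1$. For each large integer $u$ let $\Omega_u\subset\Hol(X)$ be a set of vectors of length at most $Bu$, such that $|[v,v']|\ge u^{-B}$ for distinct $v,v'\in\Omega_u$. Then, for almost every $t\in[0,t_0]$ and all large integers $u$,
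\begin{equation}\label{eq:dioph}
\log q_{g_tX}(u)\ge\frac12\sum_{v\in\Omega_u}\big(u-h_t|g_tv|\big)^+-O\big(u^2(\log u)^4\big).
\end{equation}
\end{proposition}
\begin{proof}
Constants in this proof may depend on $X$ and $B$. Fix a large integer $u$ and a point $t'\in u^{-1}\Z\cap[0,t_0]$. We show that \eqref{eq:dioph} holds for all $t\in[0,t_0]$ with $|t-t'|\le1/u$, outside a set of measure $O(u^{-4})$. Summing over $t'$ and applying the Borel--Cantelli lemma then proves the proposition.

\medskip
\textit{The lattice and the curve.}
Put $P=u^4$, $\sigma=(\log u)^4$ and $b(v)=\frac12(u-h_{t'}|g_{t'}v|)-\sigma$. List the vectors of $\Omega_u$ with $b(v)\ge\sigma$ as $v_j=(x_j,y_j)$, $1\le j\le N$. Write $b_j=b(v_j)$, and order the list so that $b_1$ is largest. By Lemma \ref{lem:geo}(i), $N\le\#\Omega_u\ll u^2$. For $|t-t'|\le1/u$ and $v\in\Omega_u$ we have $h_t|g_tv|=h_{t'}|g_{t'}v|+O(1)$. It therefore suffices to prove
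\begin{equation}\label{eq:goal}
\log q_{g_tX}(u)\ge\sum_jb_j-O(u),
\end{equation}
and we may assume that $N\ge1$.

We use the parameter $w=e^{4t}\in[1,2]$ and the functions
\[
f_j(w)=\frac2{\ell_*}\sqrt{wx_j^2+y_j^2}=\frac{2e^t}{\ell_*}|g_tv_j|\ge2.
\]
They are holomorphic and $O(u)$ on the disc $|w-\frac32|<\frac32$. Let $\widetilde f_j$ be the Taylor polynomial of $f_j$ of degree $P$ at $\frac32$. Then $f_j-\widetilde f_j\ll u(2/3)^P$ on $|w-\frac32|\le1$. By Cauchy's estimate,
\begin{equation}\label{eq:taylor}
|f_j^{(i)}-\widetilde f_j^{(i)}|\le e^{-P/3}\quad\text{on }[1,2]\qquad(0\le i\le N).
\end{equation}
Define
\[
\Lambda=\bigoplus_{j=1}^Ne^{b_j}\Z,\qquad F=\big(e^{b_j-b_1}\widetilde f_j\big)_{j=1}^N,\qquad\varepsilon=\exp\Big(-\sum_jb_j\Big).
\]
Then $1\le|F|\ll u^2$ on $[1,2]$, and $\log(1/\varepsilon)\ll u^3$. In particular $|F|\le e^P\varepsilon$.

\medskip
\textit{Independence of the lengths.}
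Let $\mathcal J\subset\{1,\dots,N\}$ have $k+1\ge2$ elements, and let $c_j$, $j\in\mathcal J$, be integers that are not all zero. We claim that there is a constant $C$ such that
\begin{equation}\label{eq:indep}
\sup_I\Big|\sum_{j\in\mathcal J}c_j\widetilde f_j\Big|\ge u^{-Ck}
\end{equation}
for every interval $I\subset[1,2]$ of length $P^{-40}$.

Fix $w\in I$ and put $\xi_j=x_j^2/(wx_j^2+y_j^2)\in[0,1]$. Then
\[
f_j^{(i)}(w)=i!\binom{1/2}{i}\xi_j^if_j(w),\qquad\Big|i!\binom{1/2}{i}\Big|\ge\frac14.
\]
For $j\ne l$,
\[
|\xi_j-\xi_l|=\frac{|[v_j,v_l]|}{(wx_j^2+y_j^2)(wx_l^2+y_l^2)}\ge u^{-B-5}.
\]
Choose $l\in\mathcal J$ with $|c_l|$ maximal, and write $\prod_{j\in\mathcal J\setminus\{l\}}(\xi-\xi_j)=\sum_{i\le k}a_i\xi^i$. Then $\sum_i|a_i|\le2^k$, and
\[
\sum_{i\le k}a_i\sum_{j\in\mathcal J}c_j\xi_j^if_j(w)=c_lf_l(w)\prod_{j\in\mathcal J\setminus\{l\}}(\xi_l-\xi_j).
\]
So $|\sum_jc_jf_j^{(i)}(w)|\ge u^{-(B+6)k}|c_l|$ for some $i\le k$. By \eqref{eq:taylor}, and since $k\ll u^2$, the same holds for the $\widetilde f_j$ with the right side halved. Applying Markov's inequality $i$ times on $I$ costs a factor of at most $(2P^{42})^k$. This proves \eqref{eq:indep}.

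\medskip
\textit{The hypotheses of Theorem \ref{thm:nondiv}.}
For $V=0$ we have $H(V)=1$ and $d_V\ge|F|\ge1$. For $V=\R^N$ we have $H(V)=1/\varepsilon\ge1$ and $d_V=\varepsilon$. Now let $0<k=\dim V<N$, and let $p_1,\dots,p_k$ be a basis of $\Lambda\cap V$. The coordinate of $p_1\wedge\dots\wedge p_k$ with index set $\mathcal J_0$ is an integer multiple of $\exp(\sum_{j\in\mathcal J_0}b_j)$. Choose $\mathcal J_0$ for which it is non-zero. This shows that $H(V)\ge1$.

Choose $\mathcal J\supset\mathcal J_0\cup\{1\}$ with $k+1$ elements. We have $H(V)\dist(F,V)=|p_1\wedge\dots\wedge p_k\wedge F|$. The coordinate of this wedge product with index set $\mathcal J$ is
\[
\exp\Big(\sum_{j\in\mathcal J\setminus\{1\}}b_j\Big)\sum_{j\in\mathcal J}c_j\widetilde f_j,
\]
where the $c_j$ are integers, not all zero. By \eqref{eq:indep}, $H(V)\sup_Id_V\ge e^{k\sigma}u^{-Ck}\ge1$.

\medskip
\textit{Applying non-divergence.}
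We use Theorem \ref{thm:nondiv} on the interval $[1,2]$, for the lines $V=\R p$. Outside a set of $w$ of measure at most $u^{-4}$, it gives
\begin{equation}\label{eq:short}
|p|\big(\dist(F(w),\R p)+\varepsilon\big)\ge e^{-C_0(\log P)^3}\qquad\text{for all }p\in\Lambda\setminus\{0\}.
\end{equation}
Take such a $w=e^{4t}$ with $|t-t'|\le1/u$, and let $q=q_{g_tX}(u)$. We may assume $q\le1/\varepsilon$, since otherwise \eqref{eq:goal} holds. By the definition of $q$,
\[
\dist(q|g_tv_j|,\Z)\ll e^{-b_j-\sigma}\qquad(1\le j\le N).
\]
Put $Q=\frac12\ell_*e^{b_1-t}q$, which tends to infinity with $u$. The $j$th coordinate of $QF(w)$ is $e^{b_j}q|g_tv_j|+O(e^{-P/4})$, by \eqref{eq:taylor}. So there is $p\in\Lambda$ with $|p-QF(w)|\ll ue^{-\sigma}$. This vector is non-zero, $|p|\ll u^2Q$, and $\dist(F(w),\R p)\ll ue^{-\sigma}/Q$. Now \eqref{eq:short} gives
\[
e^{-64C_0(\log u)^3}\ll u^3e^{-\sigma}+u^2Q\varepsilon.
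\]
Since $\sigma=(\log u)^4$, this forces $Q\varepsilon\ge e^{-\sigma}$ for large $u$. As $b_1\le u$, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Concluding the proof}
It remains to choose the sets $\Omega_u$, using the two lemmas of the appendix.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal G\subset\mathcal H$ be a Borel set of full measure on which \eqref{eq:EM} and the conclusion of Lemma \ref{lem:generic} hold. Let $\mathcal B$ be the set of $X\in\mathcal G$ with $\kappa(X)\ne\pi c/(12h(X)^2)$. It is Borel, since $h$ and $\kappa$ are obtained from lengths of saddle connections and of their paths by countably many limiting operations. By Proposition \ref{prop:error}, it suffices to show that $\mathcal B$ is null.

Let $X\in\mathcal G$. Let $\Omega_u$ contain one vector from each pair $\pm v\in\Hol(X)$ with $h|v|\le2u$. By Lemma \ref{lem:generic}, Proposition \ref{prop:dioph} applies. For $t\in[0,t_0]$ we have $h_t|g_tv|\ge h|v|/\sqrt2$, so the main term in \eqref{eq:dioph} equals $\Sigma_{g_tX}(u)$. Together with Lemma \ref{lem:dirichlet}, this shows that
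\[
\log q_{g_tX}(u)=\Sigma_{g_tX}(u)+o(u^3)
\]
for almost every $t\in[0,t_0]$. For such $t$, the last statement of Lemma \ref{lem:dirichlet} shows that $g_tX\notin\mathcal B$. The Masur--Veech measure is invariant under $g_t$, so $\mathcal B$ is null by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
The first statement follows from Lemma \ref{lem:dirichlet} and Proposition \ref{prop:error}. For the second, let $\Omega_u$ be the set given by Lemma \ref{lem:directions} with $R=u/(4h)$. It has $\gg u^2$ elements, and $h_t|g_tv|\le u/2$ for $v\in\Omega_u$ and $t\in[0,t_0]$. By Proposition \ref{prop:dioph}, $\kappa(g_tX)>0$ for almost every $t\in[0,t_0]$. Now apply this to each of the surfaces $g_{nt_0}X$, $n\in\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
The zeros given by Lemma \ref{lem:pole} show that the lower limit is at most $\kappa(X)$. Conversely, let $\rho$ run over zeros with $\re\rho<h$ and $\re\rho\to h$. Then $|\im\rho|\to\infty$, and Lemma \ref{lem:free} gives $c_0W(\im\rho/\pi)\le h-\re\rho$. So $|\im\rho|\ge\pi q_X(u)$ with $u=\log(c_0/(h-\re\rho))$, which gives the reverse inequality. The almost sure value of $\kappa$ was found in the proof of Theorem \ref{thm:main}.
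\end{proof}

\appendix

\section{Separation of holonomy vectors}
The first lemma quantifies the fact that parallel saddle connections on a typical surface are homologous \cite{EMZ03}.

\begin{lemma}\label{lem:generic}
For almost every $X\in\mathcal H$ there is $B$ such that, for all large $R$, any $v,v'\in\Hol(X)$ of length at most $R$ with $v\ne\pm v'$ satisfy $|[v,v']|\ge R^{-B}$.
\end{lemma}
\begin{proof}
The conclusion is invariant under scaling, so we may use Lebesgue measure in a bounded period chart. Identify $H_1(X,\mathcal X;\Z)$ with $\Z^n$. The chart consists of pairs $(\mathbf x,\mathbf y)\in\R^n\times\R^n$, and a class $\gamma$ has holonomy $(\gamma\cdot\mathbf x,\gamma\cdot\mathbf y)$.

Let $K$ be a non-zero integer $n\times n$ matrix and let $\delta>0$. The part of the chart where $|K\mathbf y|<\delta$ has measure $O(\delta)$. So does the part where $|K\mathbf y|\ge\delta$ and $|\mathbf x\cdot K\mathbf y|<\delta^2$. Take $\delta=\|K\|^{-n^2-1}$ and apply the Borel--Cantelli lemma. Since also $\mathbf x\cdot K\mathbf y\ne0$ almost everywhere, almost every point satisfies
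\[
|\mathbf x\cdot K\mathbf y|\gg\|K\|^{-2n^2-2}\quad\text{for all non-zero integer matrices }K.
\]

The class $\gamma$ of a saddle connection $s$ has norm $O(\ell(s))$. To see this, integrate along $s$ closed forms that vanish near $\mathcal X$ and represent a basis of $H^1(X,\mathcal X;\R)$. The class is also primitive. If $s_-\ne s_+$, this is because its boundary is primitive. Otherwise $s$ is a simple closed curve with non-zero holonomy, so it is non-separating, and some closed curve avoiding $\mathcal X$ crosses it exactly once.

Hence saddle connections with holonomies $v\ne\pm v'$ have linearly independent classes $\gamma,\gamma'$. The integer matrices $K_\pm=\gamma\gamma'^{\mathsf T}\pm\gamma'\gamma^{\mathsf T}$ are then non-zero, and have norm $O(R^2)$. Since $[v,v']=(\mathbf x\cdot K_-\mathbf y)(\mathbf x\cdot K_+\mathbf y)$, the lemma follows.
\end{proof}

The second lemma rests on the analogue of Dirichlet's theorem for saddle connection directions (see \cite{MTW18}), whose short proof we include.

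\begin{lemma}\label{lem:directions}
For every translation surface $X$ and all large $R$ there is a set of $\gg R^2$ vectors in $\Hol(X)$, of length at most $R$, any two of which satisfy $|[v,v']|\gg R^{-2}$.
\end{lemma}
\begin{proof}
The open disc of radius $\ell_*/2$ about a singularity is embedded. So there is $D>0$ such that every translation surface with the same area as $X$ has a saddle connection of length at most $D$. Given a direction $\theta$, apply this to the surface obtained from $X$ by contracting the direction $\theta$, and expanding the orthogonal direction, by the factor $R/(2D)$. For large $R$ we obtain $v\in\Hol(X)$ with $|v|\le R$ whose argument is within $4D^2/(R|v|)$ of $\theta$.

By Lemma \ref{lem:geo}(i), $\sum_{|v|\le\delta R}|v|^{-1}\ll\delta R$. So the vectors with $|v|\le\delta R$ account for a set of $\theta$ of measure $O(\delta)$. Fix $\delta$ small. Then at least half of the directions in $[\pi/6,\pi/3]$ lie within $4D^2/(\delta R^2)$ of the argument of a holonomy vector of length at most $R$. Among the holonomy vectors of length at most $R$ with argument in $[\pi/8,3\pi/8]$, choose a maximal set whose arguments are $R^{-2}$-separated. It has $\gg R^2$ elements. Two of them, with arguments $\theta$ and $\theta'$, satisfy
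\[
|[v,v']|=|v|^2|v'|^2\,|\sin(\theta-\theta')\sin(\theta+\theta')|\gg R^{-2}.\qedhere
\]
\end{proof}

\end{document}
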